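\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}{Lemma}[section]
\numberwithin{equation}{section}

\def\tr{\operatorname{tr}}
\def\Vol{\operatorname{Vol}}
\def\cR{\mathcal{R}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\C{\mathbb{C}}
\def\K{K\"ahler }
\def\p{\partial}
\def\e{\varepsilon}
\def\a{\alpha}
\def\vp{\varphi}
\def\la{\langle}
\def\ra{\rangle}
\def\ddb{\sqrt{-1}\partial\bar\partial}

\begin{document}

\title[The torus stability problem for K\"ahler metrics]{The torus stability problem for K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stability of scalar curvature rigidity on tori among \K metrics. We show that \K metrics with almost non-negative scalar curvature, whose classes do not degenerate, subconverge in $L^1$ to a flat metric. In complex dimension two they also converge in the volume preserving intrinsic flat sense, which proves the Gromov--Sormani conjecture for \K four-tori. In every higher complex dimension the conjecture fails, even for uniformly bi-Lipschitz \K metrics.
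\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL}, a metric of non-negative scalar curvature on a torus is flat. Gromov \cite{Gromov} asked whether this rigidity is stable. Sormani \cite[Conjecture 7.1]{Sormani} gave the question a precise form in real dimension three. Suppose that a sequence of tori has scalar curvature $\cR\geq -i^{-1}$, bounded volume and diameter, and a uniform lower bound on the area of closed minimal hypersurfaces (the MinA condition). Then a subsequence should converge to a flat torus in the volume preserving intrinsic flat sense, that is, in the distance of \cite{SW} and with convergence of volumes. We call this statement, in any dimension, the Gromov--Sormani conjecture.

For general Riemannian metrics the obstacle is that short-cuts can form along thin sets. Such examples were found by Lee--Naber--Neumayer \cite{LNN} in dimension at least four and by Kazaras--Xu \cite{KX} in dimension three. Stability holds if one adds a lower bound on the Ricci curvature, see Bryden--Xie \cite{BX}. For the positive mass theorem, it holds after cutting out small sets, by Dong--Song \cite{DS} in dimension three and by Klemmensen \cite{Klemmensen} for \K manifolds.

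\K metrics $\omega_i$ on a complex torus of dimension $n$ were considered by Chu--Lee \cite{CL}. Assuming a lower volume bound and an $L^p$ bound on $\omega_i$ with $p>n$, they proved subconvergence to a flat metric $\omega_\infty$ as currents, together with convergence of the volume forms. For $p=\infty$ they proved $\limsup d_{\omega_i}\leq d_{\omega_\infty}$, leaving open whether short-cuts occur. We remove the $L^p$ bound, strengthen the convergence, and show that short-cuts occur exactly when $n\geq3$.

\begin{thm}\label{main}
Let $M$ be a complex torus of dimension $n$ with a \K metric $\omega_h$. Let $\omega_i$ be \K metrics on $M$ such that, for some $\Lambda>1$,
\begin{enumerate}
\item[(i)] $\Vol(M,\omega_i)\geq\Lambda^{-1}$;
\item[(ii)] $\int_M\omega_i\wedge\omega_h^{n-1}\leq\Lambda$;
\item[(iii)] $\cR(\omega_i)\geq-i^{-1}$.
\end{enumerate}
Then there is a flat \K metric $\omega_\infty$ for which the following hold along a subsequence.
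\begin{enumerate}
\item[(a)] $\omega_i\to\omega_\infty$ and $\omega_i^n\to\omega_\infty^n$ in $L^1$, and $\omega_i^n\geq(1-o(1))\omega_\infty^n$ on $M$.
\item[(b)] If $n\leq2$, then $d_{\omega_i}\geq d_{\omega_\infty}-o(1)$ uniformly on $M\times M$, and $(M,\omega_i)\to(M,\omega_\infty)$ in the volume preserving intrinsic flat sense.
\item[(c)] If $\tr_{\omega_h}\omega_i$ is bounded in $L^p(\omega_h)$ for some $p>n$, then $d_{\omega_i}\leq d_{\omega_\infty}+o(1)$ uniformly. If also $n\leq2$, then $d_{\omega_i}\to d_{\omega_\infty}$ uniformly, so the convergence holds in the measured Gromov--Hausdorff sense.
\end{enumerate}
\end{thm}

Conditions (i) and (ii) involve only the \K classes, and they are necessary for (a). No diameter bound is needed in (b). One should not expect Gromov--Hausdorff convergence from (i)--(iii) alone, in view of the \K wells constructed on $\C^2$ by Merkel \cite{Merkel}. Part (b) rests on the following Schwarz type lemma for scalar curvature.

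\begin{thm}\label{schwarz}
Let $\a$ be a flat \K metric on a complex torus $M$ of dimension two. Let $\omega\in[\a]$ be a \K metric with $\cR(\omega)\geq-\e$, where $0<\e\leq\e_0$. Then
\[
\omega\geq(1-C\e^{1/3})\,\a
\]
outside a union of $\a$-balls whose radii have sum at most $C\e$. Moreover $d_\omega\geq d_\a-C\e^{1/3}$ on $M\times M$. The constants $\e_0,C>0$ are uniform over compact families of flat tori $(M,\a)$.
\end{thm}

We do not claim that the exponent $1/3$ is sharp. The uniformity allows the complex structure to vary.

\begin{cor}\label{GS}
Let $g_i$ be metrics on $\mathbb{T}^4$, each \K for some complex structure, with $\cR(g_i)\geq-i^{-1}$ and $\Vol(g_i)\leq\Lambda$. Suppose that every closed embedded minimal hypersurface of $g_i$ has area at least $\Lambda^{-1}$. Then a subsequence converges to a flat torus in the volume preserving intrinsic flat sense.
\end{cor}

The restriction on the dimension cannot be removed.

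\begin{thm}\label{example}
Let $\a$ be a flat \K metric on a complex torus $M$ of dimension $n\geq3$, and let $0<\eta<1$. There are \K metrics $\omega_i\in[\a]$ with
\[
\cR(\omega_i)\geq-i^{-1},\qquad(1-\eta)\a\leq\omega_i\leq(1+\eta)\a,
\]
which satisfy the MinA condition uniformly, and such that no subsequence converges to a flat torus in the Gromov--Hausdorff or the intrinsic flat sense. Moreover $\omega_i\to\a$ in $L^1$, while $\limsup d_{\omega_i}(x,y)<d_\a(x,y)$ for some $x,y\in M$.
\end{thm}

The dichotomy is visible in the linearized problem. There $\cR\geq0$ becomes $\Delta^2\vp\leq0$ for the potential. The fundamental solution $\log|z|^2$ on $\C^2$ is plurisubharmonic, whereas $-|z|^{4-2n}$ on $\C^n$, $n\geq3$, is not. To obtain a nonlinear form of this positivity, we apply the maximum principle on a space of holomorphic discs with a pole. Extremal discs and spectral factorization are also used, with different functionals, in the recent work on Kobayashi's canonical ampleness conjecture, see \cite{Iwai,Zhang}.

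\section{Estimates using an auxiliary Monge--Amp\`ere equation}

In Sections 2--4, $M=\C^n/\Gamma$, where $\Gamma$ lies in a fixed compact set $\cK$ of lattices. We put $\a=\sqrt{-1}\sum dz_j\wedge d\bar z_j$ and $V=\int_M\a^n$. We consider a \K metric $\omega=\a+\ddb\vp$, with $\sup\vp=0$, such that
\[
\cR=-\Delta_\omega F\geq-\e,\qquad\text{where }F=\log\frac{\omega^n}{\a^n},\quad\Delta_\omega=g^{j\bar k}\p_j\p_{\bar k}.
\]
Lengths are measured by $|v|_\omega^2=g_{j\bar k}v^j\bar v^k$, and $\lambda_1\leq\dots\leq\lambda_n$ are the eigenvalues of $\omega$ with respect to $\a$. Constants $C$ depend only on $n$ and $\cK$, and $\e>0$ is small in terms of the same data. Constants $C_\omega$ may also depend on $\omega$ and $\e$.

We use two standard estimates, both uniform in $\Gamma\in\cK$. First, there is $\sigma_0\in(0,1)$ with $\int_Me^{-3\sigma_0\vp}\a^n\leq C$ for all such $\vp$ \cite{Tian}. Second, the oscillation of a \K potential is bounded in terms of the $L^3$ norm of its volume ratio \cite{Kolodziej}.

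The first lemma modifies the argument of \cite{HZ} and \cite[Lemma 2.1]{CL}, which needs a bound on $\vp$. We avoid that bound by an auxiliary equation, an idea taken from Chen--Cheng \cite{CC}.

\begin{lma}\label{volume}
For $0<\sigma\leq\sigma_0$ we have $F\geq-\sigma\vp-C\sigma-\e/\sigma$ on $M$.
\end{lma}

\begin{proof}
Let $c=V^{-1}\int_Me^{-\sigma\vp}\a^n$. By H\"older's inequality, $1\leq c\leq e^{C\sigma}$. By Yau's theorem \cite{Yau} there is a \K metric $\omega_w=\a+\ddb w$ with $\omega_w^n=c^{-1}e^{-\sigma\vp}\a^n$. The two estimates above give $\operatorname{osc}w\leq C$. At a minimum point of $F+\sigma(\vp-w)$,
\[
0\leq\e+\sigma(n-\tr_\omega\omega_w).
\]
At this point the AM-GM inequality gives
\[
c^{-1}e^{-\sigma\vp-F}\leq\Big(1+\frac{\e}{n\sigma}\Big)^n\leq e^{\e/\sigma}.
\]
Hence $F+\sigma\vp\geq-\log c-\e/\sigma-\sigma\operatorname{osc}w$ everywhere.
\end{proof}

\begin{lma}\label{L1}
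We have $F\geq-C\e^{1/2}$, and
\[
\int_M|e^F-1|\,\a^n\leq C\e^{1/2},\qquad\int_M\sum_j|\lambda_j-1|\,\a^n\leq C\e^{1/4}.
\]
\end{lma}

\begin{proof}
Take $\sigma=\e^{1/2}$ in Lemma~\ref{volume} to get the first claim. The second follows because $\int(e^F-1)\a^n=0$. Since $\int\sum\lambda_j\,\a^n=nV$,
\[
\int_M\sum_j(\lambda_j-1-\log\lambda_j)\,\a^n=-\int_MF\a^n\leq C\e^{1/2}.
\]
Now use $(\lambda-1)^2\leq2(1+\lambda)(\lambda-1-\log\lambda)$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lma}\label{upper}
There is a closed set $K\subset M$ with $\Vol_\a(M\setminus K)=o(1)$ and $d_\omega\leq d_\a+o(1)$ on $K\times K$. Here $o(1)\to0$ as $\e\to0$, uniformly in $\omega$ and $\Gamma$.
\end{lma}

\begin{proof}
Put $b=(d_\omega-d_\a)_+$. We have $|v|_\omega\leq|v|\big(1+(\sum|\lambda_j-1|)^{1/2}\big)$. Integrating over all translates of a segment gives $\iint b\,dx\,dy\leq C\e^{1/8}$. Let
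\[
K=\Big\{x:\int_Mb(x,y)\,dy\leq\e^{1/16}\Big\},
\]
so that $\Vol_\a(M\setminus K)\leq C\e^{1/16}$. For $x,x'\in K$ and small $r$, there is $y\in B_r(x)$ with $b(x,y)+b(x',y)\leq C\e^{1/16}r^{-2n}$. Thus $b(x,x')\leq2r+C\e^{1/16}r^{-2n}$. Take $r=\e^{1/(64n)}$.
\end{proof}

\section{Variations of holomorphic discs}

Let $\phi=|z|^2+\vp$, a potential for $\omega$ on $\C^n$. We consider holomorphic maps from $\{|\zeta|>1\}$ to $\C^n$ of the form
\[
f(\zeta)=a\zeta+x+\sum_{k\geq1}a_k\zeta^{-k},\qquad N(f):=\sum_{k\geq1}k^2|a_k|^2<\infty.
\]
Their boundary values lie in $H^1(S^1)$, hence are continuous. Write $\la\,\cdot\,\ra$ for the mean over $|\zeta|=1$, and $\la u\ra_f=\la u\circ f\ra$. Put
\[
v=\zeta f',\qquad\tau=\la\phi_j(f)v^j\ra,\qquad H=\sum_{k\geq1}|a_k|^2,\qquad S=-\la\vp\ra_f\geq0.
\]
For $t\geq0$ let $f_t(\zeta)=f(e^{t/2}\zeta)$. Let $D$ denote the right derivative at $t=0$ along $f_t$. The $t$-derivative of the mean of a function $P$ over $|\zeta|=e^{t/2}$ equals the mean of $\zeta\p_\zeta P$, and also the mean of $\bar\zeta\p_{\bar\zeta}P$. Therefore
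\begin{equation}\label{Dtau}
D\la\phi\ra_f=\tau,\qquad D\tau=\la|v|_\omega^2\ra.
\end{equation}
In particular $\tau$ is real. The identities of this section involve at most one derivative of the maps concerned. So it suffices to check them for smooth maps, and they extend to $H^1$ by continuity.

Let $\cD$ be the set of such $f$ with $a\neq0$ and $\tau>0$. On $\cD$ we define
\[
I(f)=\la F\ra_f+\log\frac{|a|^2}{\tau}.
\]

\begin{lma}\label{size}
For $f\in\cD$ and $0<t\leq1$ we have
\begin{enumerate}
\item[(a)] $\tau\leq C_\omega|a|^2-C_\omega^{-1}\sum k|a_k|^2$;
\item[(b)] $H\leq3|a|^2+2S$ and $\tau\leq(1+t)|a|^2+S/t$.
\end{enumerate}
\end{lma}

\begin{proof}
Extend the boundary loop to the unit disc by $\tilde f=a\zeta+x+\sum a_k\bar\zeta^k$. By Stokes' theorem,
\begin{equation}\label{area}
\tau=\frac1{2\pi}\int_{|\zeta|<1}\tilde f^*\omega=\frac1\pi\int_{|\zeta|<1}\big(|a|_\omega^2-|\p_{\bar\zeta}\tilde f|_\omega^2\big)\,dA,
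\end{equation}
which gives (a). Next, the function
\[
t\mapsto\la\phi\ra_{f_t}=|x|^2+e^t|a|^2+\sum e^{-kt}|a_k|^2-S(f_t)
\]
is convex, with slope $\tau$ at $t=0$. Hence
\[
0<t\tau\leq(e^t-1)|a|^2-(1-e^{-t})H+S.
\]
This gives (b), where we take $t=1$ for the bound on $H$.
\end{proof}

We use the following spectral factorization theorem (\cite{WM}, \cite[Theorem 8.1.1]{PS}). If $P$ is a smooth positive definite Hermitian matrix function on $S^1$, then $B^*PB=\mathrm{Id}$ on $S^1$ for some matrix function $B$ which is smooth and invertible on $\{1\leq|\zeta|\leq\infty\}$ and holomorphic in its interior.

\begin{lma}\label{frame}
For $f\in\cD$ there are holomorphic maps
\[
X_j=p_j\zeta+q_j+O(\zeta^{-1}),\qquad1\leq j\leq n,
\]
from $\{|\zeta|>1\}$ to $\C^n$ such that
\begin{enumerate}
\item[(a)] $p_j\in\C a$, and $\zeta^{-1}\det(X_1,\dots,X_n)$ has no zero on $\{1\leq|\zeta|\leq\infty\}$;
\item[(b)] for $|\zeta|=1$, the $X_j(\zeta)$ form a unitary basis for $\omega$ at $f(\zeta)$;
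\item[(c)] $\sum_jN(X_j)\leq C_\omega(1+|a|^2+N(f))$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose unitary coordinates in which $a$ lies on the first axis. Write $|w|_\omega^2=w^*\mathsf{g}w$ and let $T=\operatorname{diag}(\zeta,1,\dots,1)$. If $f$ is smooth up to $S^1$, factorize $P=T^*\mathsf{g}(f)T$ and let the $X_j$ be the columns of $TB$. Then (a) and (b) hold, and $|B|+|B^{-1}|\leq C_\omega$.

The matrix $Y=B^{-1}\p_\theta B$ has only negative Fourier modes, so it is orthogonal to $Y^*$ in $L^2$. Since $Y+Y^*=-B^*(\p_\theta P)B$, we obtain $\|Y\|_{L^2}\leq C_\omega(1+\|v\|_{L^2})$. This gives (c).

For general $f$, apply this to $f_t$ and take a weak $H^1$ limit of $B$ as $t\to0$. The convergence is uniform and $B^{-1}$ stays bounded, so (a)--(c) persist.
\end{proof}

Given $f\in\cD$, fix such a frame. For a functional $\Phi$ on $\cD$, put
\[
L\Phi=\sum_j\p_s\p_{\bar s}\big|_{s=0}\Phi(f+sX_j),\qquad\cA\Phi=L\Phi+\tau^{-1}D\Phi.
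\]
Note that $\cA\Phi\geq0$ at a local minimum of $\Phi$. The next lemma is the key computation.

\begin{lma}\label{key}
We have $\cA I\leq-\la\cR\ra_f$ and $\cA\la\phi\ra_f=n+1$.
\end{lma}

\begin{proof}
By Lemma~\ref{frame}(b), $L\la u\ra_f=\la\Delta_\omega u\ra_f$ for every smooth function $u$. With \eqref{Dtau} this proves the second claim. Since $p_j\in\C a$, we have $L\log|a|^2=0$, and clearly $D\log|a|^2=1$.

We next differentiate $\tau=D\la\phi\ra_f$ along $f+sX_j$. At $s=0$,
\[
\tau_j:=\p_s\tau=\la g_{k\bar l}X_j^k\bar v^l\ra,\qquad\p_s\p_{\bar s}\tau=D\la|X_j|_\omega^2\ra.
\]
Here $D$ acts on both $f$ and $X_j$. The Gram matrix of the $X_j$ is the identity on $S^1$, so its trace and its log-determinant have the same radial derivative there. The log-determinant is $F\circ f+\log|\det(X_1,\dots,X_n)|^2$. By Lemma~\ref{frame}(a), the mean of the last term over $|\zeta|=e^{t/2}$ is $t$ plus a constant. Hence
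\[
L\tau=D\la F\ra_f+1.
\]
Combining these formulas with \eqref{Dtau},
\begin{align*}
LI&=-\la\cR\ra_f-\frac{D\la F\ra_f+1}{\tau}+\frac{\sum_j|\tau_j|^2}{\tau^2},\\
\frac{DI}{\tau}&=\frac{D\la F\ra_f+1}{\tau}-\frac{\la|v|_\omega^2\ra}{\tau^2}.
\end{align*}
The $X_j$ are orthonormal in $L^2(S^1)$ for the norm $\la|\cdot|_\omega^2\ra$. Bessel's inequality gives $\sum|\tau_j|^2\leq\la|v|_\omega^2\ra$, and the lemma follows.
\end{proof}

Let $a$ be an eigenvector for $\lambda_n$ at $x$. By \eqref{area}, the disc $x+sa\zeta$ lies in $\cD$ for $s>0$, and
\begin{equation}\label{small}
\lim_{s\to0}I(x+sa\zeta)=\log(\lambda_1\cdots\lambda_{n-1})(x).
\end{equation}
So a lower bound for $I$ bounds the metric from below when $n=2$.

\section{Lower bound for the metric in dimension two}

In this section $n=2$. We set
\[
\delta=4\e,\qquad u=1+F\geq\tfrac12,\qquad Q=\int_Mu\,\omega\wedge\a.
\]
We will improve the inequalities
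\begin{equation}\label{hyp}
\lambda_1\geq\tfrac9{10}e^{\delta\vp},\qquad Q\leq2V,
\end{equation}
and then use a continuity argument to show that they always hold.

Since $\int\cR\,\omega^2=0$, the positive measure $\mu=(\cR+\e)\omega^2$ has mass $\e V$, and $\int|\cR|\,\omega^2\leq2\e V$. Integration by parts gives, for any function $\Psi$,
\begin{equation}\label{parts}
\int_Mu\,\ddb\Psi\wedge\omega=-\frac12\int_M\Psi\cR\,\omega^2.
\end{equation}

Fix $r_0=r_0(\cK)$ such that balls of radius $2r_0$ embed in $M$. By cutting off, choose non-negative functions $G$ and $G_1$ on $M$, smooth away from $0$, which equal $\log(4r_0^2/|z|^2)$ and $|z|$ respectively on $B_{r_0}(0)$. Then $\ddb G\leq C\a$. Since $\ddb|z|\geq\a/(4|z|)$, we also have $\ddb G_1\geq(G-C)\a$. The convolutions $U=G*\mu$ and $\psi=G_1*\mu$ are smooth, and
\begin{equation}\label{Upsi}
U\geq0,\quad\ddb U\leq C\e\a,\quad|\psi|\leq C\e,\quad\ddb\psi\geq(U-C\e)\a.
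\end{equation}

\begin{lma}\label{potential}
If \eqref{hyp} holds, then $-\vp\leq C(1+U)$.
\end{lma}

\begin{proof}
Fix $y\in M$. Taking $\Psi=-G(\cdot-y)$ in \eqref{parts}, we get
\begin{equation}\label{lines}
\int_{B_{r_0}(y)}u\,\ddb\log|z-y|^2\wedge\omega\leq CQ+\tfrac12U(y).
\end{equation}
By Crofton's formula, the left side is a constant multiple of the average of $\int_{\ell\cap B_{r_0}(y)}u\,\omega$ over the complex lines $\ell$ through $y$.

On such a line, with Euclidean coordinate $w$ centred at $y$, write $\omega|_\ell=h\,\a|_\ell$. By \eqref{hyp} and Lemma~\ref{volume} with $\sigma=\sigma_0$,
\[
h\leq\lambda_2=e^F/\lambda_1\leq\tfrac{10}9e^{F-\delta\vp}\leq Ce^{2F}.
\]
So $\log^+h\leq Cu$. Considering separately the cases $h\geq r_0/|w|$ and $h<r_0/|w|$, we find
\[
h\log\frac{r_0}{|w|}\leq Cuh+\frac{r_0}{|w|}\log\frac{r_0}{|w|}\qquad\text{for }|w|<r_0.
\]
Let $\bar\vp_\ell$ be the mean of $\vp$ on $\ell\cap\p B_{r_0}(y)$. Jensen's formula gives
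\[
r_0^2+\bar\vp_\ell-\vp(y)=\frac2\pi\int_{|w|<r_0}h\log\frac{r_0}{|w|}\,dA\leq C+C\int_{\ell\cap B_{r_0}(y)}u\,\omega.
\]
The average of $\bar\vp_\ell$ over $\ell$ is the mean of $\vp$ on $\p B_{r_0}(y)$. This is at least $-C$, because $\vp+|z-y|^2$ is subharmonic and $\int|\vp|\a^2\leq C$. Averaging over $\ell$ and using \eqref{lines} proves the lemma.
\end{proof}

\begin{lma}\label{improveQ}
If \eqref{hyp} holds, then $Q\leq\frac98V+C\e$.
\end{lma}

\begin{proof}
Taking $\Psi=\psi$ in \eqref{parts} and using \eqref{Upsi}, we get $\int uU\,\omega\wedge\a\leq C\e$. So the set $\{U\geq2\}$ contributes at most $C\e$ to $Q$.

By Lemma~\ref{potential}, $\vp\geq-C_0$ on $\{U\leq2\}$ for a uniform constant $C_0$. Let $\chi$ be smooth and convex, with $\chi(0)=0$, $\chi'=0$ on $(-\infty,-C_0-1]$ and $\chi'=1$ on $[-C_0,\infty)$. Then $\ddb\chi(\vp)\geq\chi'(\vp)(\omega-\a)$, and \eqref{parts} gives
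\[
\int_Mu\chi'(\vp)(\omega^2-\omega\wedge\a)\leq C\e.
\]
Where $\chi'(\vp)\neq0$, \eqref{hyp} gives $\lambda_1\geq\frac34$, and therefore
\[
\omega^2-\tfrac32\omega\wedge\a=\big((\lambda_1-\tfrac34)(\lambda_2-\tfrac34)-\tfrac9{16}\big)\a^2\geq-\tfrac9{16}\a^2.
\]
Since $\int u\,\a^2\leq\int e^F\a^2=V$, we conclude that
\[
\frac12\int_{\{U\leq2\}}u\,\omega\wedge\a\leq\frac9{16}V+C\e.\qedhere
\]
\end{proof}

\begin{lma}\label{improveL}
If \eqref{hyp} holds, then $\log\lambda_1\geq\delta\vp-C\e^{1/3}$.
\end{lma}

\begin{proof}
Let $\sigma=\e^{1/3}$ and $A=2/\sigma$. On $\cD_A=\{f\in\cD:|a|\leq A\}$ consider
\[
W=I-\delta J,\qquad J=\la\phi\ra_f-|x|^2+\psi(x)=|a|^2+H-S+\psi(x).
\]
This functional is invariant under translation by $\Gamma$. We will show that $W\geq-C\sigma$. On the discs in \eqref{small} we have $J\to\vp(x)+\psi(x)$, so the lemma will follow.

\medskip
\noindent\emph{Step 1: large discs.} Lemma~\ref{size}(b) gives
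\begin{equation}\label{WI}
W\geq I-\delta S-C\sigma\quad\text{on }\cD_A.
\end{equation}
If $|a|=A$, the same lemma with $t=\sigma$ gives $\log(\tau/|a|^2)\leq\sigma+\sigma S/4$. By Lemma~\ref{volume}, $\la F\ra_f\geq\sigma S-C\sigma$. Hence $W\geq-C_1\sigma$ when $|a|=A$, for a uniform constant $C_1>0$.

\medskip
\noindent\emph{Step 2: a minimizing disc.} Suppose that $\inf_{\cD_A}W<-C_1\sigma$. For small $\kappa>0$ the same is true of
\[
W_\kappa=W+\kappa\Big(\log\frac{A^2}{|a|^2}+N\Big)\geq W.
\]
By Lemma~\ref{size}(a), on $\cD_A$ we have
\[
\tau\leq C_\omega|a|^2,\qquad\sum k|a_k|^2\leq C_\omega,\qquad\big|W-\log(|a|^2/\tau)\big|\leq C_\omega.
\]
So along a minimizing sequence for $W_\kappa$, $N$ is bounded, and $|a|$ and $\tau$ stay away from zero. We may keep $x$ in a fundamental domain. Under weak $H^1$ convergence, $W$ is continuous and $N$ is lower semicontinuous. Thus $W_\kappa$ has a minimizer $f\in\cD_A$. It satisfies $W(f)<-C_1\sigma$, so $|a|<A$ by Step 1. Consequently $\cA W_\kappa\geq0$ at $f$.

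By Lemma~\ref{frame}(c),
\[
\cA N\leq C_\omega(1+N)-\tau^{-1}\sum k^3|a_k|^2\leq C_\omega.
\]
The last step uses $\tau\leq C_\omega$ and $N^2\leq\sum k|a_k|^2\cdot\sum k^3|a_k|^2$. (If the last sum were infinite, then $DW_\kappa=-\infty$, which is impossible at a minimum.) Also $\cA\log|a|^2>0$. Lemma~\ref{key} now gives
\begin{equation}\label{contra}
0\leq\e-\delta\,\cA J+C_\omega\kappa,
\end{equation}
where $C_\omega$ is independent of $\kappa$. The term $x$ is unchanged along $f_t$, and it becomes $x+sq_j$ along $f+sX_j$. So by Lemma~\ref{key} and \eqref{Upsi},
\begin{equation}\label{AJ}
\cA J\geq3-\big(1+C\e-U(x)\big)\sum_j|q_j|^2.
\end{equation}
We claim that $\cA J\geq\frac12$. Since $\delta=4\e$, this contradicts \eqref{contra} for small $\kappa$ and finishes the proof. The claim is clear if $U(x)\geq2$, so we assume $U(x)<2$.

\medskip
\noindent\emph{Step 3: $S\leq C$ at the minimizer.} We combine $W(f)<0$ with \eqref{WI}, Lemma~\ref{volume} for $\sigma_0$, and $\tau\leq2|a|^2+S$. This gives
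\[
\tfrac12\sigma_0S\leq C+\log(2+S/|a|^2),
\]
and hence $S\leq C(1+\log^+|a|^{-1})$. We may therefore assume that $|a|$ is smaller than a uniform constant of our choice. Then $H\leq C\log|a|^{-1}$ by Lemma~\ref{size}(b).

Put $T=\log|a|^{-2}$, $\rho=|a|^{1/3}$ and $\hat f=f_{2T/3}$. The leading coefficient of $\hat f$ has norm $\rho$. Its negative modes have sum at most $2\rho^2\sqrt H\leq\rho$ on $S^1$. So $\hat f(S^1)\subset\bar B_{2\rho}(x)$. We claim that for all $y\in M$,
\begin{equation}\label{mean}
\la G(\cdot-y)\ra_{\hat f}\leq G(x-y)+C.
\end{equation}
This is clear if $d_\a(x,y)\geq4\rho$. Otherwise lift $y$ to $B_{4\rho}(x)$. The function $\log|(\hat f-y)/\zeta|$ is subharmonic on $\{1<|\zeta|\leq\infty\}$ and equals $\log\rho$ at $\infty$. Hence $\la\log|\hat f-y|\ra\geq\log\rho$, and \eqref{mean} follows. Integrating \eqref{mean} against $\mu$ gives $\la U\ra_{\hat f}\leq C$.

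By \eqref{Upsi}, $C_2\e|z-x|^2-U$ is plurisubharmonic for a uniform constant $C_2$. So
\[
\beta(t)=C_2\e\Big(e^t|a|^2+\sum e^{-kt}|a_k|^2\Big)-\la U\ra_{f_t}
\]
is convex. We have $\beta(T)\leq C$ and $\beta(2T/3)\geq-C$. Therefore
\[
\beta(0)\geq3\beta(2T/3)-2\beta(T)\geq-C.
\]
It follows that $\la U\ra_f\leq C+C\e H\leq C+C\e S$. Lemma~\ref{potential} then gives $S\leq C+C\e S$, so $S\leq C$.

\medskip
\noindent\emph{Step 4: the bound on $q_j$.} Let $m=m_0+m_1\zeta^{-1}+\cdots$ be the outer function on $\{|\zeta|>1\}$ with $|m|^2=e^{\delta\vp\circ f}\leq1$ on $S^1$ and $m_0=e^{-\delta S/2}$. By Step 3 and Parseval's identity,
\[
1-C\e\leq m_0\leq1,\qquad|m_1|^2\leq1-m_0^2\leq C\e.
\]
On $S^1$ we have $\sum|X_j|^2=\tr_\omega\a\leq2/\lambda_1$. Parseval's identity for $mX_j$ and \eqref{hyp} give
\[
\sum_j\big(|m_0p_j|^2+|m_0q_j+m_1p_j|^2\big)\leq\la e^{\delta\vp}\tr_\omega\a\ra_f\leq\frac{20}9.
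\]
Hence $\sum|q_j|^2\leq\frac{20}9+C\e^{1/2}\leq\frac73$. By \eqref{AJ}, $\cA J\geq\frac12$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{schwarz}]
After a linear change of coordinates, $(M,\a)$ is as in Section 2. Let $\omega(t)$ be the K\"ahler--Ricci flow starting at $\omega$. By Cao's theorem \cite{Cao}, it exists for all $t\geq0$ in the class $[\a]$ and converges smoothly to $\omega(\infty)=\a$. Since $(\p_t-\Delta)\cR\geq0$, the bound $\cR\geq-\e$ is preserved.

The set of $t\in[0,\infty]$ at which \eqref{hyp} holds is closed and contains $\infty$. It is open, because by Lemmas~\ref{improveQ} and \ref{improveL} both inequalities in \eqref{hyp} are strict whenever \eqref{hyp} holds. So \eqref{hyp} holds for $\omega$. Lemmas~\ref{potential} and \ref{improveL} then give
\begin{equation}\label{pointwise}
\omega\geq e^{-C\e^{1/3}-C\e U}\a\quad\text{on }M.
\end{equation}

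Let $Z$ be the set of $x$ such that $\mu(B_r(x))>r$ for some $r>0$. By the Vitali covering lemma, $Z$ is covered by balls whose radii have sum at most $5\e V$. For $x\notin Z$,
\[
U(x)\leq C\e+C\int_0^{r_0}\mu(B_r(x))\,\frac{dr}r\leq C.
\]
With \eqref{pointwise}, this proves the first assertion.

Finally, let $\gamma$ be a curve from $x$ to $y$. The function $d_\a(x,\cdot)$ maps $Z$ to a set of measure at most $10\e V$, and its image on $\gamma$ contains $[0,d_\a(x,y)]$. So the part of $\gamma$ outside $Z$ has $\a$-length at least $d_\a(x,y)-10\e V$. This proves the distance estimate.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\a_i$ be the translation invariant form in $[\omega_i]$. By (i) and (ii), the positive Hermitian forms $\a_i$ have determinant bounded below and trace bounded above. After passing to a subsequence, $\a_i\to\omega_\infty$ for a flat \K metric $\omega_\infty$. So the tori $(M,\a_i)$ lie in a compact family, and it suffices to compare $\omega=\omega_i$ with $\a=\a_i$, taking $\e=i^{-1}$. Part (a) is then Lemma~\ref{L1}.

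We turn to (b). Theorem~\ref{schwarz} for $n=2$, and Lemma~\ref{L1} for $n=1$, give
\begin{equation}\label{lower}
d_\omega\geq d_\a-o(1).
\end{equation}
The volumes of $\omega$ and $\a$ agree, so it remains to estimate their intrinsic flat distance. By definition \cite{SW}, this is the infimum of $\mathbf{M}(P)+\mathbf{M}(B)$, where $P$ and $B$ are integral currents with $\Phi_{1\#}[M]-\Phi_{0\#}[M]=P+\p B$, and $\Phi_0,\Phi_1$ are distance preserving maps of the two spaces into a common complete metric space. We argue in the spirit of Allen--Perales--Sormani \cite{APS}.

Let $\hat\omega=\omega+\a$, and let $K$ be given by Lemma~\ref{upper}. As $n\leq2$, Lemma~\ref{L1} shows that $\hat\omega^n-2^n\a^n\to0$ in $L^1$. Hence $\Vol_{\hat\omega}(M\setminus K)\leq\nu$ for some positive $\nu=o(1)$. The function $d_\omega(\cdot,K)$ is $1$-Lipschitz for $\hat\omega$. By the coarea formula there is $r\in(0,\sqrt\nu)$ such that $\Omega=\{d_\omega(\cdot,K)<r\}$ has $\hat\omega$-perimeter at most $\sqrt\nu$. By Lemma~\ref{upper} and \eqref{lower},
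\[
|d_\omega-d_\a|\leq\eta\quad\text{on }\Omega\times\Omega
\]
for some positive $\eta=o(1)$.

We may therefore extend the metrics of $(M,d_\omega)$ and $(M,d_\a)$ to their disjoint union by
\[
d(x,y)=\inf_{z\in\Omega}\big(d_\omega(x,z)+\eta+d_\a(z,y)\big).
\]
Embed this union isometrically in $\ell^\infty$. We obtain distance preserving maps $\Phi_0$ and $\Phi_1$ with $\|\Phi_0-\Phi_1\|\leq\eta$ on $\Omega$. The map
\[
\Phi(t,x)=(1-t/\eta)\Phi_0(x)+(t/\eta)\Phi_1(x)
\]
is $2$-Lipschitz on $[0,\eta]\times\bar\Omega$, for the product distance defined by $\hat\omega$. Let $B=\Phi_\#[[0,\eta]\times\Omega]$, so that $\mathbf{M}(B)\leq C\eta$. The current $P=\Phi_{1\#}[M]-\Phi_{0\#}[M]-\p B$ consists of the two images of $M\setminus\Omega$ and the image of $[0,\eta]\times\p\Omega$. So $\mathbf{M}(P)\leq C(\nu+\eta\sqrt\nu)$. This proves (b).

For (c) we may take $p<\infty$. The Euclidean gradient of $d_\omega(x,\cdot)$ is at most $(\tr_\a\omega)^{1/2}$, which is bounded in $L^{2p}$. Morrey's inequality gives $d_\omega\leq C'd_\a^{1-n/p}$ with $C'$ independent of $i$. The set $K$ is $o(1)$-dense in $(M,d_\a)$. So the upper bound of Lemma~\ref{upper} extends to $M\times M$. The last assertion follows from this, (a) and (b).
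\end{proof}

\begin{proof}[Proof of Corollary~\ref{GS}]
A \K manifold diffeomorphic to a torus is biholomorphic to a complex torus \cite{Catanese}. So we may write each member of the sequence as $(\C^2/\Gamma,\omega)$, with $\omega$ cohomologous to the standard form $\a$. The proof of Theorem~\ref{main}(b) is uniform over compact sets of lattices. It therefore suffices to show that $\Gamma$ stays in such a set.

Let $\xi$ be a non-zero element of the dual lattice $\Gamma^*$. Then $\xi$ is the differential of a map $M\to\mathbb{R}/\mathbb{Z}$ with homologically non-trivial fibres. In real dimension four, an area minimizer in their homology class is supported on a smooth embedded minimal hypersurface. So every fibre has area at least $\Lambda^{-1}$.

The form $|\xi|_\omega^2\,\omega^2$ is a constant multiple of $\sqrt{-1}\,\xi^{1,0}\wedge\xi^{0,1}\wedge\omega$, so its integral depends only on $[\omega]$. By the coarea formula and the Cauchy--Schwarz inequality,
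\[
\Lambda^{-1}\leq\int_M|\xi|_\omega\,d\mathrm{vol}_\omega\leq|\xi|_\a\Vol(M).
\]
Hence every such $\xi$ has $|\xi|_\a\geq\Lambda^{-2}$. By Minkowski's theorem, some such $\xi$ has $|\xi|_\a\leq c\Vol(M)^{-1/4}$, with $c$ absolute. So $\Vol(M)$ is bounded below as well as above. Mahler's compactness theorem now applies to $\Gamma^*$, and hence to $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
Let $\gamma$ be a shortest closed geodesic of $(M,\a)$. Choose unitary coordinates near $\gamma$, with $z_1=x_1+\sqrt{-1}y_1$, such that $\gamma$ is the $x_1$-axis. The transverse variable is
\[
\xi=(y_1,z_2,\dots,z_n)\in\mathbb{R}^m,\qquad m=2n-1\geq5.
\]
Choose a smooth function $h>0$ on $\mathbb{R}^m$, equal to $|\xi|^{-m-1/2}$ for large $|\xi|$, such that
\begin{equation}\label{cone}
\int_{\mathbb{R}^m}|\xi|^{2-m}\Big(1-(m-2)\frac{y_1^2}{|\xi|^2}\Big)h\,d\xi<0.
\end{equation}
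As $m>3$, this can be arranged by adding a large bump near a non-zero point of the $y_1$-axis.

Let $w=-|\xi|^{4-m}*h$, regarded as a function on $\C^n$ independent of $x_1$. Then $\Delta_\a^2w=-c_mh$ with $c_m>0$. The number $w_{1\bar1}(0)$ is $(m-4)/4$ times the integral in \eqref{cone}, so it is negative. We also have
\begin{equation}\label{decay}
|\nabla^kw|\leq C_k(1+|\xi|)^{4-m-k}\qquad\text{for all }k\geq0.
\end{equation}
To see this, split the convolution with a cut-off at distance about $|\xi|/2$ from $\xi$. Differentiate $h$ in the near part and the kernel in the far part.

For small $s>0$, the form $\a+s\ddb w$ is a \K metric on $\C^n$. Its scalar curvature is
\begin{align*}
\cR&=-s\Delta_\a^2w+O\big(s^2(|\nabla^2w||\nabla^4w|+|\nabla^3w|^2)\big)\\
&=s\,c_mh+O\big(s^2(1+|\xi|)^{2-2m}\big).
\end{align*}
Since $2m-2>m+\frac12$, this is positive for small $s$.

Fix such an $s$. Fix a cut-off $\chi(\xi)$, supported in an embedded tube about $\gamma$ and equal to $1$ for $|\xi|\leq r_1$. For small $r>0$, define on $M$
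\[
\omega_r=\a+s\,\ddb\big(\chi(\xi)\,r^2w(\xi/r)\big).
\]
On $\{|\xi|\leq r_1\}$ this is a rescaling of the metric above, so $\cR(\omega_r)>0$ there. On compact subsets of $M\setminus\gamma$, the potential is $O(r^{m-2})$ in every $C^k$ norm, by \eqref{decay}. Hence $\cR(\omega_r)\geq-Cr^{m-2}$ on $M$. Moreover $|\omega_r-\a|\leq Cs$, which gives the two-sided bound if $s$ is small, and $\omega_r\to\a$ in $L^1$. Along $\gamma$,
\[
|\p_{x_1}|_{\omega_r}^2=1+s\,w_{1\bar1}(0)=:\theta^2<1,
\]
independently of $r$. We take $\omega_i=\omega_{r(i)}$, with $r(i)\to0$ fast enough. Then $d_{\omega_i}\leq\theta d_\a$ for nearby points of $\gamma$.

We next check the MinA condition. On $\{|\xi|\leq r_1\}$, the Christoffel symbols of $\omega_r$ are $O(s/|\xi|)$ by \eqref{decay}. So the trace of the Hessian of $|\xi|^2$ on any real hyperplane is at least $2(m-1)-Cs$, which is positive for small $s$. By the maximum principle, every closed minimal hypersurface contains a point outside this tube. Near such points the metrics converge smoothly to $\a$, and the monotonicity formula bounds the area uniformly from below.

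The metrics are uniformly bi-Lipschitz. By \cite[Theorem A.1]{HLS}, any subsequence has a further subsequence along which $d_{\omega_i}$ converges uniformly to a metric $d$, and $(M,d)$ is both the Gromov--Hausdorff and the intrinsic flat limit. Locally on $M\setminus\gamma$ we have $d=d_\a$.

Suppose that $(M,d)$ were a flat torus. Then the identity $(M,d_\a)\to(M,d)$ would be a homeomorphism of flat manifolds which is a local isometry off $\gamma$. The complement of $\gamma$ in a small ball is connected and dense. So in flat charts the identity would be a Euclidean motion near every point. This contradicts $d\leq\theta d_\a$ for nearby points of $\gamma$.
\end{proof}

The first two lemmas do not use flatness. They give the following improvement of the corresponding convergence statement in \cite[Theorem 3.1]{CL}.

\begin{thm}
Let $M$ be a compact \K manifold with $c_1(M)=0$. Let $\omega_i$ be \K metrics with $\cR(\omega_i)\geq-i^{-1}$ whose classes lie in a compact subset of the \K cone. Then conclusion {\rm(a)} of Theorem~\ref{main} holds along a subsequence, with $\omega_\infty$ Ricci flat.
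\end{thm}

\begin{proof}
Let $\a_i\in[\omega_i]$ be the Ricci flat metric \cite{Yau}. It depends continuously on the class in the $C^\infty$ topology, so a subsequence converges smoothly to a Ricci flat metric $\omega_\infty$. In particular, the two estimates quoted in Section 2 hold uniformly for $\a_i$. Apart from these, the proofs of Lemmas~\ref{volume} and \ref{L1} use only $\cR=-\Delta_\omega F$ and $[\omega]=[\a]$. They therefore apply to $\omega_i$ and $\a_i$.
\end{proof}

\end{document}
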